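\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\bf Proof }}{\hfill $\Box$\medskip}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rA}{\mathcal{A}}
\newcommand{\rD}{\mathcal{D}}
\newcommand{\rE}{\mathcal{E}}
\newcommand{\rL}{\mathcal{L}}
\newcommand{\rQ}{\mathcal{Q}}
\newcommand{\rT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\Cov}{\mathop{\rm Cov}\nolimits}
\newcommand{\wt}{\widetilde}
\newcommand{\ps}[2]{\langle #1\,,\,#2\rangle_k}

\begin{document}

\title{The KPZ Exponent\\for Open Quantum Spin Chains\\and Classical Lattice Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
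\maketitle

\begin{abstract}
In one dimension, a conserved quantity with a nonlinear flux is predicted to spread over a distance $t^{2/3}$ in time $t$, whatever the microscopic dynamics. We prove this for translation invariant, finite range Lindblad dynamics on the spin-1/2 chain which conserve the particle number, preserve the Bernoulli product states and have non-degenerate jump operators. The Hamiltonian is otherwise arbitrary, and neither integrability nor monotonicity is assumed. At every density where the flux has nonzero curvature, the diffusivity lies between two positive multiples of $t^{1/3}$, for all $t\geq1$. This establishes, with the exact exponent, the superdiffusion conjectured by Ampelogiannis and Doyon.

The result applies in particular to classical exclusion processes with speed change, for which the known bounds were $t^{1/4}$ and $t^{1/2}$, in the sense of Laplace transforms. The proof rests on an explicit approximate solution of the Poisson equation for the current. This solution is the mean maximum of a random walk, and it is the same for all the models.
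\end{abstract}

\tableofcontents

\section{Introduction}
Driven chains with one conserved quantity are the basic examples of anomalous transport. Consider such a chain in a stationary state of density $p$. Let $S(x,t)$ be the covariance between the occupation of site $0$ at time $0$ and that of site $x$ at time $t$, and let $j(\rho)$ be the mean current at density $\rho$. The function $S$ travels with velocity $v=j'(p)$. If $j''(p)\neq0$, the prediction of \cite{BKS85} and of Kardar, Parisi and Zhang \cite{KPZ} is that
\begin{equation}\label{E:prediction}
\sum_{x\in\ZZ}(x-vt)^2\,S(x,t)\ \mbox{ is of order }\ t^{4/3}\,.
\end{equation}
In other words, the diffusivity grows like $t^{1/3}$.

For classical systems, this exponent has been obtained in models with a special structure. Bal\'azs and Sepp\"al\"ainen \cite{B-S} proved (\ref{E:prediction}) for the asymmetric simple exclusion process. Related results hold for some zero range processes \cite{BKS12}, for the KPZ equation \cite{BQS} and for some interacting diffusions \cite{LNS}. These proofs use monotonicity or convexity. Quastel and Valk\'o \cite{QV1} treated finite range exclusion with constant rates, by a comparison due to Sethuraman \cite{Set}. For general lattice gases with Bernoulli invariant measures, the best result we know of is \cite{QV2}, which extends the method of \cite{LQSY}. It places the diffusivity between $t^{1/4}$ and $t^{1/2}$, in the sense of Laplace transforms.

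Much less is proved for open quantum chains, although KPZ behavior is expected and has been studied in particular models \cite{JKB}, \cite{Liu}. Ampelogiannis and Doyon \cite{A-D} obtained a positive lower bound on the Green--Kubo coefficient for a family of nearest neighbor Lindblad chains. They conjectured that this coefficient is infinite, and left this as an open problem.

\smallskip
We prove (\ref{E:prediction}), with upper and lower bounds at each time $t\geq1$, for a class of quantum chains which contains their family and the classical lattice gases with speed change.

Our starting point is the method of Attal, Guillotin-Plantard and Sabot \cite{AGS} for Open Quantum Random Walks. They solve the Poisson equation for the displacement by means of a single observable $L$, and they read the asymptotic variance from $L$. The invariant laws of the quantum trajectories are never needed. For an infinite chain satisfying (\ref{E:prediction}) the asymptotic variance is infinite, so one can only hope for approximate solutions $L$, one for each length scale $\ell$. We give them explicitly: $L$ is the mean of the largest gap between the height function of the chain and an independent random height function. The exponent results from balancing the size of $L$, its dissipation and the error in the equation.

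Several ingredients are borrowed. Correctors of a similar form give the variance of the KPZ equation on a torus \cite{DGK}. Lemma \ref{L:duality} is the skew time reversal symmetry of the totally asymmetric exclusion process (TASEP), see \cite{MQR}. The operators of Section \ref{SS:sorting} are a form of the local conserved operators of TASEP \cite{G-M}. Bounding an operator without flux by the Dirichlet form is Varadhan's sector condition \cite{Var}, which also underlies \cite{Set}, \cite{QV1} and \cite{Q-S}. The new observation is that \emph{signed} combinations of the conserved operators of TASEP reproduce the flux of every model exactly, while they all share the same approximate corrector.

\smallskip
Section \ref{S:notations} fixes the notations. Section \ref{S:chains} presents the chains, some examples and a dissipation estimate. Section \ref{S:rules} contains the algebraic part of the argument, and Section \ref{S:poisson} solves the Poisson equation. The main result, Theorem \ref{T:main}, is stated and proved in Section \ref{S:main}. Section \ref{S:classical} applies it to classical lattice gases.

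\section{General Notations}\label{S:notations}
Each site of $\ZZ$ carries a copy of $\CC^2$, with $\sigma^+=|1\rangle\langle0|$, $\sigma^-=|0\rangle\langle1|$ and $n=\sigma^+\sigma^-$. For a finite interval $\Lambda$ we put $N_\Lambda=\sum_{x\in\Lambda}n_x$, and we let $\rA_\Lambda$ be the algebra of operators supported in $\Lambda$ which commute with $N_\Lambda$. The elements of $\rA=\bigcup_\Lambda\rA_\Lambda$ are called \emph{local}. Translations are denoted by $\tau_x$, with $\tau_xn_y=n_{x+y}$ and $\tau=\tau_1$.

Let $\omega_\rho$ be the product state with one-site density matrix $\rho\,n+(1-\rho)(I-n)$. It is a trace on $\rA$. We fix $p\in(0,1)$ and put
$$
\omega=\omega_p\,,\qquad\chi=p(1-p)\,,\qquad\|f\|^2=\omega(f^*f)\,.
$$
Let $L^2$ be the completion of $\rA$ for this norm. Left and right multiplications by local operators are bounded on $L^2$. The letters $C,c$ denote positive constants. They may depend on $p$, on the model and on the local operators under discussion, but never on the parameters $t$, $k$, $\ell$ introduced below.

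\smallskip
Diagonal operators are identified with functions of $\eta\in\{0,1\}^\ZZ$, on which $\omega_\rho$ is the Bernoulli measure. We write $\hat\eta_A=\prod_{y\in A}(\eta_y-p)$. We use three orthogonal projections of $L^2$:
\begin{itemize}
\item $\Pi$ projects onto the diagonal operators;
\item $\pi_r$ projects onto $\rA_{(-r,r]}$, with $\pi_0f=\omega(f)$;
\item $\rE_\Lambda$ projects onto the closed span of the products $\varphi(N_\Lambda)\,g$, where $g\in\rA$ is supported outside $\Lambda$. On functions, it is the average over the permutations of the sites of $\Lambda$.
\end{itemize}

Let $\rQ$ be the space of those $f\in L^2$ for which $\|f-\pi_rf\|$ decreases exponentially in $r$. Such an $f$ is the sum of a constant and of the local terms $(\pi_{r+1}-\pi_r)f$. The generators and the sums over translations used below cost at most a power of $r$ on each of these terms. Identities involving them therefore extend from $\rA$ to $\rQ$, and we use this freely.

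\smallskip
For $k\in\RR$ and $f,g\in\rQ$ we put
$$
\ps fg=\sum_{x\in\ZZ}e^{-ikx}\big(\omega(f^*\,\tau_xg)-\omega(f^*)\,\omega(g)\big)\,.
$$
This is a nonnegative Hermitian form, with seminorm $\|\cdot\|_k$. The constants and the elements $\tau f-e^{ik}f$ are null vectors. For an integer $\ell\geq1$ we also put
$$
[f]_\ell=\sup_{m=0,1,2,\ldots}e^{m/4}\,\|f-\pi_{m\ell}f\|\,.
$$
If $f\in\rA_\Lambda$ then $\|f\|_k^2\leq2|\Lambda|\,\|f\|^2$. Applying this to each $(\pi_{(m+1)\ell}-\pi_{m\ell})f$ and summing gives
\begin{equation}\label{E:norms}
\|f\|_k\leq C\sqrt\ell\;[f]_\ell\,.
\end{equation}

Two formal sums will be convenient:
$$
f^{(k)}=\sum_{x\in\ZZ}e^{-ikx}\,\tau_xf\,,\qquad h(x)=\sum_{y\leq x}n_y\,.
$$
They only appear under a bounded linear map $b$ which vanishes on the range of some $\rE_\Lambda$. Then $bf^{(k)}=\sum_xe^{-ikx}b(\tau_xf)$ converges in $L^2$ for $f\in\rQ$. We define $b\,h(x)$ by restricting the sum to $y\in\Lambda$. It is zero unless $x$ and $x+1$ both belong to $\Lambda$. We write $b_x=\tau_x\,b\,\tau_{-x}$ for the translates of $b$.

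\section{Open Quantum Spin Chains}\label{S:chains}

\subsection{General Setup}
We are given a self-adjoint operator $H$ and finitely many jump operators $V_\alpha$, all supported in a finite interval $\Lambda_0$. In the Heisenberg picture the generator is $\rL=\sum_x\rL_x$, where $\rL_x=\tau_x\rL_0\tau_{-x}$ and
$$
\rL_0f=i[H,f]+\sum_\alpha\Big(V_\alpha^*fV_\alpha-\frac12V_\alpha^*V_\alpha f-\frac12fV_\alpha^*V_\alpha\Big)\,.
$$
The following hypotheses are in force throughout.

\medskip\noindent
\ \ (H1)\ :\ \emph{$H$ and the $V_\alpha$ commute with $N_{\Lambda_0}$.}

\smallskip\noindent
\ \ (H2)\ :\ \emph{$\omega_\rho(\rL f)=0$ for all $f\in\rA$ and all $\rho\in[0,1]$.}

\smallskip\noindent
\ \ (H3)\ :\ \emph{$\sigma_0^+\sigma_1^-$ is a polynomial in the operators $\tau_xV_\alpha$ and $\tau_xV_\alpha^*$.}

\medskip
Since $\omega_\rho$ is a trace, (H2) does not involve $H$. It holds whenever $\sum_\alpha[V_\alpha,V_\alpha^*]=\tau o-o$ for some $o\in\rA$.

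We use the following consequence of the Lieb--Robinson bound \cite{NVZ}. The finite volume dynamics converge to a translation invariant semigroup $P_t$. For $f\in\rA$, the operator $P_tf$ is approximated in operator norm by elements of $\rA_{(-r,r]}$, with an error exponentially small in $r$, uniformly for bounded $t$. Moreover $\frac d{dt}P_tf=P_t\rL f=\rL P_tf$.

\smallskip
The \emph{current} through the bond $(0,1)$ is the local operator $J=-\sum_x\rL_xh(0)$. It satisfies
\begin{equation}\label{E:continuity}
\rL n_0=\tau_{-1}J-J\,.
\end{equation}
The \emph{flux}, the \emph{velocity} and the \emph{current in the moving frame} are
$$
\boxed{\ \ j(\rho)=\omega_\rho(J)\,,\qquad v=j'(p)\,,\qquad w=J-j(p)-v\,(n_0-p)\,.\ \ }
$$
Our object of study is the correlation function
$$
S(x,t)=\omega\big((n_0-p)\,P_t(n_x-p)\big)\,.
$$
It is real and decreases exponentially in $x$, but it need not be positive. By (\ref{E:continuity}) we have $\sum_xS(x,t)=\chi$.

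\subsection{Examples}\label{SS:examples}
The simplest example has jump operators
$$
V_1=\sqrt{\gamma_+}\;\sigma_0^-\sigma_1^+\,,\qquad V_2=\sqrt{\gamma_-}\;\sigma_0^+\sigma_1^-\,,\qquad\gamma_+\neq\gamma_-\,,
$$
and any $H$ satisfying (H1), for instance the XXZ interaction. Here $\sum_\alpha[V_\alpha,V_\alpha^*]=(\gamma_+-\gamma_-)(n_1-n_0)$, so the hypotheses hold. The flux is $j(\rho)=(\gamma_+-\gamma_-)\rho(1-\rho)$. When $H$ contains a hopping term, the dynamics does not preserve the diagonal operators.

\smallskip
The chains of \cite{A-D} have a nearest neighbor Hamiltonian and jump operators
$$
V_\alpha=a_\alpha\,\sigma_0^+\sigma_1^-+b_\alpha\,\sigma_0^-\sigma_1^++\mbox{(a diagonal operator on $\{0,1\}$)}\,.
$$
They are subject to the condition $\sum_\alpha[V_\alpha,V_\alpha^*]=\kappa\,(n_1-n_0)$, where $\kappa=\sum_\alpha(|b_\alpha|^2-|a_\alpha|^2)$. Thus (H1) and (H2) hold, and $j(\rho)=\kappa\rho(1-\rho)$. Superdiffusion is conjectured there for $\kappa\neq0$. In that case the $*$-algebra generated by the $V_\alpha$ contains $n_1-n_0$, hence the projections onto $|10\rangle$ and $|01\rangle$. Placing $V_\alpha$ and $V_\alpha^*$ between these projections gives $a_\alpha\sigma_0^+\sigma_1^-$ and $\bar b_\alpha\sigma_0^+\sigma_1^-$. One of these coefficients is nonzero, so (H3) holds as well.

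\subsection{Dissipation}
The product rule for Lindblad generators reads
$$
\rL(f^*g)-(\rL f)^*g-f^*\rL g=\sum_{x,\alpha}[\tau_xV_\alpha,f]^*\,[\tau_xV_\alpha,g]\,.
$$
Apply $\omega$, use (H2) and sum over the translates of $g$. For $f,g\in\rQ$ this gives
\begin{equation}\label{E:dirichlet}
\ps f{\rL g}+\ps{\rL f}g=-2\,\rD_k(f,g)\,,
\end{equation}
where
$$
\rD_k(f,g)=\frac12\sum_\alpha\omega\big([V_\alpha,f^{(k)}]^*\,[V_\alpha,g^{(k)}]\big)\,.
$$
We write $\rD_k(f)=\rD_k(f,f)$. In particular, $\|P_tf\|_k$ is nonincreasing in $t$ for $f\in\rA$. The next lemma is the only place where (H3) is used.

\begin{lemma}\label{L:coercive}
Let $Z\in L^2$ commute with $N_\Lambda$ and satisfy $\rE_\Lambda Z=0$. Then, for all $u\in\rQ$,
$$
\big|\omega\big((u^{(k)})^*Z\big)\big|\leq C_\Lambda\,\|Z\|\;\rD_k(u)^{1/2}\,.
$$
\end{lemma}
\begin{proof}
Let $(s_i)$ be the list of the operators $\sigma_y^+\sigma_{y+1}^-$ supported in $\Lambda$ and of their adjoints. They generate the differences $n_y-n_{y+1}$, which separate the configurations with a given value of $N_\Lambda$, and they connect all these configurations. Their commutant in $\rA_\Lambda$ therefore consists of the functions of $N_\Lambda$. The orthogonal complement of this commutant is the sum of the ranges of the maps $[s_i,\cdot\,]$.

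The elements of $L^2$ commuting with $N_\Lambda$ form the tensor product of the finite dimensional space $\rA_\Lambda$ with the $L^2$ space of the other sites. Hence $Z=\sum_i[s_i,Z_i]$ with $\|Z_i\|\leq C_\Lambda\|Z\|$, and
$$
\omega\big((u^{(k)})^*Z\big)=\sum_i\omega\big([s_i^*,u^{(k)}]^*Z_i\big)\,.
$$
By (H3), the Leibniz rule and translation invariance,
$$
\|[s_i^*,u^{(k)}]\|^2\leq C\sum_\alpha\big(\|[V_\alpha,u^{(k)}]\|^2+\|[V_\alpha^*,u^{(k)}]\|^2\big)=2C\big(\rD_k(u)+\rD_{-k}(u^*)\big)\,.
$$
Finally $\langle u^*,\rL u^*\rangle_{-k}$ is the complex conjugate of $\ps u{\rL u}$, because $\omega$ is a trace. By (\ref{E:dirichlet}), $\rD_{-k}(u^*)=\rD_k(u)$.
\end{proof}

\section{Local Rules}\label{S:rules}
This section only deals with functions of $\eta$. A \emph{local rule} on an interval $\Lambda$ is an operator
$$
bf(\eta)=\sum_\zeta c(\eta_\Lambda,\zeta)\,\big(f(\eta^\zeta)-f(\eta)\big)\,.
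$$
Here $\zeta$ runs over the configurations on $\Lambda$ with as many particles as the restriction $\eta_\Lambda$, and $\eta^\zeta$ is $\eta$ with $\eta_\Lambda$ replaced by $\zeta$. The rates $c$ are real numbers \emph{of arbitrary sign}. We put
$$
B=\sum_xb_x\,,\qquad J_B=-\sum_xb_xh(0)\,,\qquad j_B(\rho)=\omega_\rho(J_B)\,.
$$
The flux $j_B$ is a polynomial which vanishes at $0$ and $1$. We call $b$, or $B$, \emph{balanced} if $\omega_\rho(Bf)=0$ for all local $f$ and all $\rho$.

\subsection{Rules Without Flux}
Since $b$ conserves $N_\Lambda$, there is a function $d$ of $\eta_\Lambda$, independent of $\rho$, such that $\omega_\rho(bf)=\omega_\rho(df)$ for all $f$. We call it the \emph{divergence} of $b$.

\begin{lemma}\label{L:sector}
Let $b$ be balanced.

\noindent 1) There is a local function $\psi$ such that $d=\tau\psi-\psi$.

\noindent 2) If $j_B$ is identically zero, there is a local rule $\bar b$, on some interval $\bar\Lambda$, which gives the same $B$ and the same $J_B$ and satisfies $\rE_{\bar\Lambda}\,\bar b=0$.
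\end{lemma}
\begin{proof}
Write $d=\sum_Ad_A\hat\eta_A$. We have $d_\emptyset=0$ since $b1=0$. For $A\neq\emptyset$, the relation $\omega(B\hat\eta_A)=0$ says that $\sum_xd_{A+x}=0$. So $d$ is a combination of differences of translates, which gives 1).

By translation invariance, with covariances taken under $\omega_\rho$,
\begin{align*}
j_B(\rho)&=\omega_\rho\Big(b\sum_{y\in\Lambda}y\,\eta_y\Big)=\sum_yy\,\Cov(\tau\psi-\psi,\eta_y)\\
&=\sum_y\Cov(\psi,\eta_y)=\rho(1-\rho)\,\frac d{d\rho}\,\omega_\rho(\psi)\,.
\end{align*}
If $j_B=0$, we may subtract a constant from $\psi$ and assume $\omega_\rho(\psi)=0$ for all $\rho$. Let $\Lambda'$ be an interval supporting $\psi$. The polynomials $\rho^m(1-\rho)^{|\Lambda'|-m}$ are linearly independent, so $\rE_{\Lambda'}\psi=0$. The local rule $\beta f=\psi\,(f-\rE_{\Lambda'}f)$ then has divergence $\psi$.

Put $\bar b=b-\beta_1+\beta_0$, and let $\bar\Lambda$ contain all the sites involved. The added terms telescope in $B$ and in $J_B$, and $\bar b$ has divergence zero. For a local function $g$ in the range of $\rE_{\bar\Lambda}$ we get $\omega(g\,\bar bf)=\omega(\bar b(gf))=0$. This proves 2).
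\end{proof}

\subsection{Sorting Operators}\label{SS:sorting}
Let $T_x$ be the map which changes the pattern $10$ on the sites $x,x+1$ into $01$, and leaves the other patterns unchanged. Let $\wt T_x$ change $01$ into $10$. They act on functions by composition, and we put $e_x=T_x-I$ and $\wt e_x=\wt T_x-I$. The generator of TASEP is $\sum_xe_x$.

A \emph{height function} for $\eta$ is a map $h:\ZZ\to\ZZ$ with $h(x)-h(x-1)=\eta_x$. The two maps modify it only at $x$:
\begin{align*}
T_xh(x)&=\max\big(h(x-1),\,h(x+1)-1\big)\,,\\
\wt T_xh(x)&=\min\big(h(x-1)+1,\,h(x+1)\big)\,.
\end{align*}
This agrees with our convention for the formal sum $h(x)$. If $q$ is a polynomial in the $e_x$, we define $\wt q$ by reversing each word and replacing each $e_x$ by $\wt e_x$.

\begin{lemma}\label{L:duality}
Let $\mathbf F(h,\wt h)=\sup_y\big(h(y)-\wt h(y)\big)$, on the pairs of height functions for which this is finite. Then $q\,\mathbf F=\wt q\,\mathbf F$, where $q$ acts on $h$ and $\wt q$ acts on $\wt h$.
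\end{lemma}
\begin{proof}
All increments are $0$ or $1$. Hence both $T_xh(x)-\wt h(x)$ and $h(x)-\wt T_x\wt h(x)$ are at most the larger of the values of $h-\wt h$ at $x-1$ and $x+1$. Therefore
$$
\mathbf F(T_xh,\wt h)=\sup_{y\neq x}\big(h(y)-\wt h(y)\big)=\mathbf F(h,\wt T_x\wt h)\,,
$$
that is, $e_x\mathbf F=\wt e_x\mathbf F$. Operators acting on different variables commute, so $e_xe_y\mathbf F=\wt e_y\wt e_x\mathbf F$, and likewise for longer words.
\end{proof}

\begin{proposition}\label{P:flux}
Let $\phi$ be a real polynomial with $\phi(0)=\phi(1)=0$. There is a real polynomial $q$ in the $e_x$, without constant term, such that $Q=\sum_xq_x$ and $\wt Q=\sum_x\wt q_x$ are balanced and
$$
j_Q=\phi\,,\qquad j_{\wt Q}=-\phi\,.
$$
\end{proposition}
\begin{proof}
We work with formal power series in a variable $z$. Put $R_x=I+ze_x$ and
$$
q^{[r]}=(R_0R_1\cdots R_r)^{-1}\,e_0\,(R_1\cdots R_r)\,.
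$$
We have $q^{[r]}-q^{[r-1]}=z\,R_r^{-1}\,[q^{[r-1]},e_r]$, and $q^{[r-2]}$ commutes with $e_r$. By induction, $q^{[r]}-q^{[r-1]}=O(z^r)$. So $q^{[r]}$ has a limit $q(z)$, each coefficient of which is a polynomial in finitely many $e_x$, without constant term. Let $Q(z)$ and $\wt Q(z)$ be the corresponding sums of translates.

Let $f$ be a local function, or let $f=h(0)$. In the expression $R_{-r}\cdots R_rf$, the factors lying to the right of the support act trivially, and each extension of the support to the left costs a factor $z$. Each coefficient is thus independent of $r$ for large $r$. Call $\rT f$ the limit. We have $\rT h(0)=h(0)-g$, where $g$ has local coefficients. Differentiating the product gives
\begin{equation}\label{E:logder}
\partial_z\rT=\rT\,Q(z)\,.
\end{equation}

Put $\theta_x=(1-z)^{-\eta_x}$. Checking the four patterns on $x,x+1$ shows that $\omega_\rho(\theta_x\,R_xf)=\omega_\rho(\theta_{x+1}f)$ for all local $f$. Hence
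$$
\omega_\rho(\theta_{-r}\,R_{-r}\cdots R_rf)=\omega_\rho(\theta_{r+1}\,f)\,.
$$
For fixed $f$ and $r\to\infty$, both sides factorize at each order in $z$, and we obtain $\omega_\rho(\rT f)=\omega_\rho(f)$. Taking instead $f=\eta_{-r}+\cdots+\eta_0$, we obtain
$$
\omega_\rho(g)=\frac{\omega_\rho(\theta_0\eta_0)}{\omega_\rho(\theta_0)}-\rho=\frac{z\rho(1-\rho)}{1-z(1-\rho)}\,.
$$
Now apply $\omega_\rho$ to (\ref{E:logder}). On local functions this shows that $Q(z)$ is balanced. On $h(0)$ it gives
$$
j_{Q(z)}(\rho)=\partial_z\,\omega_\rho(g)=\sum_{m\geq1}m\,z^{m-1}\rho(1-\rho)^m\,.
$$

Let $\wt\rT$ be the limit of $\wt R_r\cdots\wt R_{-r}$. It is the image of $\rT$ under the reflection $y\mapsto1-y$. So it preserves $\omega_\rho$, and $\wt\rT h(0)=h(0)+\wt g$ with $\omega_\rho(\wt g)=\omega_\rho(g)$. Reversing the words in (\ref{E:logder}) gives $\partial_z\wt\rT=\wt Q(z)\,\wt\rT$. Since $\wt\rT=I+O(z)$ is invertible on series with local coefficients, $\wt Q(z)$ is balanced. The same identity applied to $h(0)$ then gives $j_{\wt Q(z)}=-\partial_z\,\omega_\rho(g)$.

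The polynomials $\rho(1-\rho)^m$, $m\geq1$, span all the polynomials vanishing at $0$ and $1$. A finite linear combination of the coefficients of $q(z)$ therefore has the required properties.
\end{proof}

\section{The Poisson Equation}\label{S:poisson}

\subsection{The Corrector}
Let $\ell$ be an integer with $\ell\geq\ell_0=4/\min(p,1-p)^2$. Put $\vartheta(u)=\max(-1,\min(u,1))$ and
$$
\varrho_y=p+\ell^{-1/2}\,\vartheta(y/\ell)\,.
$$
Let $\eta$ have law $\omega$. Let $\xi$ be a second configuration, independent of $\eta$, whose coordinates are independent with means $\varrho_y$. We write $\EE_\xi$ for the expectation in $\xi$ alone, $\EE$ for the joint expectation, and $\hat\xi_A=\prod_{y\in A}(\xi_y-\varrho_y)$. The difference of the two height functions, normalized at the origin, is the two-sided random walk
$$
W(x)=\sum_y(\eta_y-\xi_y)\,\big(\one_{y\leq x}-\one_{y\leq0}\big)\,.
$$
It drifts to $-\infty$ on both sides. Let $F=\max_xW(x)$ and let $X$ be the leftmost maximizer. The \emph{corrector} at scale $\ell$ is
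$$
\boxed{\ \ L(\eta)=\EE_\xi\Big[\max_{x\in\ZZ}W(x)\Big]\,.\ \ }
$$

\begin{lemma}\label{L:local}
Put $F_r=\max_{|x|\leq r}W(x)$. For all integers $r\geq0$,
\begin{equation}\label{E:tails}
\PP(|X|\geq r)\leq Ce^{-3r/(4\ell)}\,,\qquad\EE\big[(F-F_r)^2\big]\leq C\ell\,e^{-3r/(4\ell)}\,.
\end{equation}
Consequently $L\in\rQ$ and $\|L\|_k\leq C\ell$. Moreover, for all functions $G(\xi)$ and $Y(x,\xi)$,
\begin{align}
\big[\,\EE_\xi[GF]\,\big]_\ell&\leq C\sqrt\ell\;\EE_\xi\big[|G|^2\big]^{1/2}\,,\label{E:GF}\\
\big[\,\EE_\xi[Y(X,\xi)]\,\big]_\ell&\leq C\;\EE_\xi\big[\sup_x|Y(x,\xi)|^2\big]^{1/2}\,.\label{E:YX}
\end{align}
\end{lemma}
\begin{proof}
We have $\EE W(x)\leq-\ell^{-1/2}(|x|-\ell)$. By Hoeffding's lemma,
$$
\exp\Big(\frac{W(x)-\EE W(x)}{\sqrt\ell}-\frac{|x|}{4\ell}\Big)
$$
is a supermartingale in $|x|$ on each half-line. The maximal inequality gives, for $s\geq0$,
$$
\PP\Big(\sup_{|x|\geq r}W(x)\geq s\sqrt\ell\Big)\leq2\,e^{1-s-3r/(4\ell)}\,.
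$$
Since $W(X)\geq0$ and $F_r\geq0$, this implies (\ref{E:tails}).

The function $\EE_\xi[GF_r]$ only depends on the sites of $(-r,r]$. So (\ref{E:GF}) follows from (\ref{E:tails}) and the Cauchy--Schwarz inequality. Taking $G=1$ and using (\ref{E:norms}) gives the claims on $L$. For (\ref{E:YX}), replace $X$ by the leftmost maximizer of $W$ on $[-r,r]$, which equals $X$ when $|X|\leq r$, and argue in the same way.
\end{proof}

We record two integration by parts formulas. Up to adding the constant $\one_{y\leq0}$ to $W$, changing $\xi_y$ from $0$ to $1$ lowers $W(x)$ by $1$ for all $x\geq y$. This lowers the maximum by $1$ if $X\geq y$ before the change, and leaves it unchanged otherwise. Changing $\eta_y$ from $1$ to $0$ has the same effect. Therefore
\begin{align}
\EE_\xi\big[G\,(\xi_y-\varrho_y)\,F\big]&=-\varrho_y\;\EE_\xi\big[G\,(1-\xi_y)\,(\one_{y\leq X}-\one_{y\leq0})\big]\,,\label{E:ibpxi}\\
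\EE\big[G\,(\eta_y-p)\,F\big]&=(1-p)\;\EE\big[G\,\eta_y\,(\one_{y\leq X}-\one_{y\leq0})\big]\,,\label{E:ibpeta}
\end{align}
for bounded $G$ not depending on $\xi_y$, respectively on $\eta_y$.

We also need a standard maximal inequality. Suppose that the variables $\gamma_y$ are centered, bounded by $\gamma$, and that each depends only on the coordinates within a fixed distance of $y$. Splitting them into finitely many independent families and using Doob's inequality, we get
\begin{equation}\label{E:doob}
\EE\Big[\max_{x\leq r}\Big|\sum_{y=1}^x\gamma_y\Big|^4\Big]^{1/4}\leq C\gamma\sqrt r\,.
\end{equation}

The next lemma shows that $L$ detects the curvature of the flux.

\begin{lemma}\label{L:overlap}
There is a constant $c_*>0$, depending only on $p$, with the following property. Let $f\in\rA$, put $\phi(\rho)=\omega_\rho(f)$, and assume $\phi'(p)=0$. Then, for $|k|\leq1/\ell$,
$$
\Big|\,\ell^{-1/2}\ps Lf-c_*\,\phi''(p)\Big|\leq\delta_\ell+C\,|k|\,\ell\,,
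$$
where $\delta_\ell$ does not depend on $k$ and tends to $0$ as $\ell\to\infty$. In particular $|\ps Lf|\leq C\sqrt\ell$.
\end{lemma}
\begin{proof}
As $L$ is diagonal, we may replace $f$ by $\Pi f=\sum_Af_A\hat\eta_A$. We have $\sum_{|A|=1}f_A=0$ and $2\sum_{|A|=2}f_A=\phi''(p)$. The part of degree one has seminorm $O(|k|)$, so it contributes $O(|k|\ell)$ to $\ps Lf$. Translating a set $A$ by a fixed amount also changes $\ps L{\hat\eta_A}$ by $O(|k|\ell)$. It remains to treat $\hat\eta_A$ with $|A|\geq2$ and $\max A=0$.

Put $A'=A\setminus\{0\}$, $\gamma_y=\hat\eta_{A'+y}\,\eta_y$ and
$$
M_k(x)=\sum_ye^{-iky}\,\gamma_y\,\big(\one_{y\leq x}-\one_{y\leq0}\big)\,.
$$
By (\ref{E:ibpeta}), $\ps L{\hat\eta_A}=(1-p)\,\EE[M_k(X)]$. Split according to the events $m\ell\leq|X|<(m+1)\ell$, and use the Cauchy--Schwarz inequality, (\ref{E:tails}) and (\ref{E:doob}). This gives
\begin{equation}\label{E:UI}
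\EE\big[M_0(X)^2\big]\leq C\ell\,,\qquad\EE\big[|M_k(X)-M_0(X)|^2\big]\leq Ck^2\ell^3\,.
\end{equation}
So we only have to find the limit of $\ell^{-1/2}\,\EE[M_0(X)]$.

We apply Donsker's theorem for bounded, finitely dependent variables, scaling space by $\ell$ and heights by $\sqrt\ell$. The centered partial sums of $\eta$ and of $\xi$ converge to independent two-sided Brownian motions $\mathsf B$ and $\mathsf B'$, each of variance $\chi$. Thus $W$ converges to
$$
u\mapsto\mathsf B(u)-\mathsf B'(u)-\int_0^u\vartheta\,.
$$
This process has almost surely a unique maximizer $X_*$. Next, $\gamma_y=p\,\hat\eta_{A'+y}+\hat\eta_{A+y}$, and monomials of degree at least two are orthogonal to those of degree one. Hence $M_0$ converges jointly to $p\,\one_{|A|=2}\,\mathsf B+\mathsf B''$, where $\mathsf B''$ is a centered Brownian motion independent of $(\mathsf B,\mathsf B')$.

By (\ref{E:tails}) the variables $X/\ell$ are tight, so they converge jointly to $X_*$. By (\ref{E:UI}) the expectations converge too:
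$$
\lim_{\ell\to\infty}\ell^{-1/2}\,\EE[M_0(X)]=p\,\one_{|A|=2}\;\EE[\mathsf B(X_*)]\,.
$$
The estimate follows, with $c_*=\frac\chi2\,\EE[\mathsf B(X_*)]$. The symmetry $(\mathsf B,\mathsf B')\mapsto(-\mathsf B',-\mathsf B)$ gives $2\,\EE[\mathsf B(X_*)]=\EE[(\mathsf B-\mathsf B')(X_*)]$. This is positive, because $\int_0^u\vartheta\geq0$ and the maximum is almost surely positive.
\end{proof}

\subsection{The Equation for Sorting Operators}

\begin{lemma}\label{L:sortpoisson}
Let $Q$ be as in Proposition \ref{P:flux} and put $v_Q=j_Q'(p)$. Then
$$
\big[\,QL-J_Q+v_Q\,(\eta_1+\tau L-L)\,\big]_\ell\leq\frac C\ell\,.
$$
\end{lemma}
\begin{proof}
We write $f\approx g$ when $[f-g]_\ell\leq C/\ell$. This relation ignores additive constants. We shall show that
\begin{equation}\label{E:two}
QL-J_Q\approx-v_Q\,\EE_\xi[\varrho_X]\qquad\mbox{and}\qquad\eta_1+\tau L-L\approx\EE_\xi[\varrho_X]\,.
\end{equation}

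\smallskip
\emph{First step: a summation formula.} Call $\Theta=\sum_A\Theta_A\hat\xi_A$ \emph{admissible} if the sum runs over nonempty subsets of $[-\ell-C,\ell+C]$ of diameter at most $C$, and $|\Theta_A|\leq C\ell^{-3/2}$. We claim that for such a $\Theta$,
\begin{equation}\label{E:summation}
\EE_\xi[\Theta F]\approx-\EE_\xi[\mu(X)]\,,\qquad\mbox{where}\quad\mu(x)=\sum_{y\leq x}\EE_\xi[\Theta\,\xi_y]\,.
\end{equation}
Indeed, apply (\ref{E:ibpxi}) at the largest point of each $A$. Up to a constant, $\EE_\xi[\Theta F]$ equals $-\EE_\xi\big[\sum_{y\leq X}\Gamma_y\big]$, with
$$
\Gamma_y=\varrho_y\,(1-\xi_y)\sum_{\max A=y}\Theta_A\,\hat\xi_{A\setminus\{y\}}\,.
$$
The mean of $\Gamma_y$ is $\varrho_y(1-\varrho_y)\,\Theta_{\{y\}}=\EE_\xi[\Theta\,\xi_y]$. There are $O(\ell)$ nonzero variables $\Gamma_y$, each of size $O(\ell^{-3/2})$. By (\ref{E:doob}), the supremum of their centered partial sums has $L^2$ norm $O(1/\ell)$. The claim follows from (\ref{E:YX}).

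\smallskip
\emph{Second step: moving $Q$ onto $\xi$.} If $h,\wt h$ are height functions for $\eta,\xi$, then $\mathbf F=F+h(0)-\wt h(0)$. Lemma \ref{L:duality}, summed over the translates of $q$, gives
$$
QF-J_Q(\eta)=\wt QF+J_{\wt Q}(\xi)\,.
$$
The series converge in $L^2$ by (\ref{E:tails}). Hence $QL-J_Q=\EE_\xi[\wt QF]$, up to a constant.

Let $d$ be the divergence of $\wt q$. Define local functions $d_x$ by $\EE_\xi[\wt q_xf]=\EE_\xi[d_xf]$. The profile $\varrho$ is $\ell^{-3/2}$-Lipschitz, and it is constant on each side of $[-\ell,\ell]$. Therefore $d_x-\tau_xd$ is $O(\ell^{-3/2})$, and it vanishes for $|x|>\ell+C$. By Lemma \ref{L:sector},
$$
\sum_{|x|\leq r}\tau_xd=\tau_{r+1}\psi-\tau_{-r}\psi\,,
$$
which is independent of any given local $f$ when $r$ is large. It follows that
$$
\EE_\xi[\wt Qf]=\EE_\xi[\Theta f]\,,\qquad\Theta=\sum_x(d_x-\tau_xd)+\mbox{constant}\,.
$$
Taking $f=1$ shows that $\Theta$ is centered, hence admissible. The identity extends from $f=F_r$ to $f=F$ by (\ref{E:tails}).

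We now compute $\mu$. We have $\EE_\xi[\Theta\,\xi_y]=\EE_\xi[\wt Q\xi_y]=\EE_\xi[\tau_{y-1}J_{\wt Q}-\tau_yJ_{\wt Q}]$. Thus, up to a constant, $\mu(x)$ equals
$$
-\EE_\xi[\tau_xJ_{\wt Q}]=j_Q(\varrho_x)+O(\ell^{-3/2})=j_Q(p)+v_Q\,(\varrho_x-p)+O(1/\ell)\,,
$$
uniformly in $x$. With (\ref{E:summation}) and (\ref{E:YX}), this proves the first relation in (\ref{E:two}).

\smallskip
\emph{Third step: translating $L$.} Translating $\eta$ amounts to replacing the profile $(\varrho_y)$ by $(\varrho_{y-1})$ and normalizing $W$ at the site $1$. Precisely,
$$
\tau L=\EE_\xi[\Xi F]-\eta_1+\varrho_0\,,\qquad\Xi=\prod_y\big(1+\lambda_y(\xi_y-\varrho_y)\big)\,,
$$
where $\lambda_y=(\varrho_{y-1}-\varrho_y)/(\varrho_y(1-\varrho_y))$. Write $\Xi=1+\Theta+G$, where now $\Theta=\sum_y\lambda_y(\xi_y-\varrho_y)$. As $\sum_y\lambda_y^2\leq C\ell^{-2}$, orthogonality gives $\EE_\xi[G^2]\leq C\ell^{-4}$. So $\EE_\xi[GF]\approx0$ by (\ref{E:GF}). The function $\Theta$ is admissible, and its $\mu(x)$ is $-\varrho_x$ up to a constant. Formula (\ref{E:summation}) gives the second relation in (\ref{E:two}).
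\end{proof}

\subsection{The Equation for the Quantum Chain}

\begin{proposition}\label{P:poisson}
Let $\ell\geq\ell_0$ and $|k|\leq1/\ell$. Then $\rD_k(L)\leq C\sqrt\ell$ and
$$
\boxed{\ \ (\rL+ikv)\,L=w+Z+\varepsilon\,,\ \ }
$$
where $Z,\varepsilon\in\rQ$ satisfy, for all $u\in\rQ$,
$$
|\ps uZ|\leq C\,\ell^{1/4}\,\rD_k(u)^{1/2}\,,\qquad\|\varepsilon\|_k\leq C\,\ell^{-1/2}\,.
$$
\end{proposition}
\begin{proof}
We have $\|\tau L-L-ikL\|_k\leq Ck^2\ell$ and $\|\eta_1-\eta_0\|_k\leq C|k|$. Lemma \ref{L:sortpoisson} and (\ref{E:norms}) therefore give
\begin{equation}\label{E:Qk}
\big\|(Q+ikv_Q)L-(J_Q-v_Q\,\eta_0)\big\|_k\leq C\ell^{-1/2}\,.
\end{equation}

We first use this for TASEP, $Q=\sum_xe_x$. Let $\nabla f$ be the change in $f$ when $\eta_0$ and $\eta_1$ are exchanged. For TASEP, identity (\ref{E:dirichlet}) reads $-\re\ps L{QL}=\frac14\|\nabla L^{(k)}\|^2$. Pair (\ref{E:Qk}) with $L$ and take real parts. By Lemma \ref{L:overlap} and the bound $\|L\|_k\leq C\ell$, we get
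$$
\|\nabla L^{(k)}\|^2\leq C\sqrt\ell\,.
$$
The same bound holds on every bond, by translation invariance. Adjacent transpositions generate the permutations of an interval, so
\begin{equation}\label{E:gradient}
\big\|(I-\rE_\Lambda)L^{(k)}\big\|\leq C_\Lambda\,\ell^{1/4}\,.
\end{equation}
The $V_\alpha$ commute with the range of $\rE_{\Lambda_0}$. Hence $\rD_k(L)\leq C\sqrt\ell$.

\smallskip
On functions, $\Pi\rL_0$ is the local rule with rates $c(\zeta,\zeta')=\sum_\alpha|\langle\zeta'|V_\alpha|\zeta\rangle|^2$. Since $\omega_\rho\circ\Pi=\omega_\rho$, this rule is balanced and its flux is $j$. Choose $q$ by Proposition \ref{P:flux}, with $j_Q=j$. Then $\Pi\rL_0-q$ is balanced and has no flux. Let $\bar b$ be the rule which Lemma \ref{L:sector} associates with it, and define, on functions,
$$
b=\bar b+(I-\Pi)\rL_0\,.
$$
Let $\Lambda$ contain $\bar\Lambda$ and $\Lambda_0$. The map $b$ is bounded and vanishes on the functions in the range of $\rE_\Lambda$. For a function $f$, the operator $(I-\Pi)\rL_0f$ commutes with $N_\Lambda$, is diagonal outside $\Lambda$ and has zero diagonal part. So it is annihilated by $\rE_\Lambda$, as is $\bar bf$. All the values of $b$ thus satisfy the assumptions of Lemma \ref{L:coercive}.

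Put
$$
Z=\sum_xb_x\big(L+h(0)\big)=(\rL L-J)-(QL-J_Q)\,.
$$
Translating each term back to the origin, we find
$$
\ps uZ=\omega\Big((u^{(k)})^*\Big(bL^{(k)}+\sum_xe^{-ikx}\,b\,h(x)\Big)\Big)\,.
$$
The last sum has a bounded number of nonzero terms, and $\|bL^{(k)}\|\leq C\ell^{1/4}$ by (\ref{E:gradient}). Lemma \ref{L:coercive} gives the bound on $Z$. Finally $v_Q=v$, so that $\varepsilon=(\rL+ikv)L-w-Z$ differs by a constant from the element estimated in (\ref{E:Qk}).
\end{proof}

The operator $Q$ chosen above has, in general, negative rates. This does no harm, since it only enters through identities and is never exponentiated.

\section{The KPZ Exponent}\label{S:main}

\subsection{The Main Theorem}
We measure the spreading of $S$ at the wave number $k$ by
$$
\Sigma(k,t)=\sum_{x\in\ZZ}\big(1-\cos(k(x-vt))\big)\,S(x,t)\,.
$$

\begin{theorem}\label{T:main}
Assume (H1), (H2) and (H3), and let $p\in(0,1)$ satisfy $j''(p)\neq0$. There are constants $c,C>0$ such that, for all $t\geq1$,
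\begin{equation}\label{E:main}
c\,k^2t^{4/3}\leq\Sigma(k,t)\leq C\,k^2t^{4/3}\qquad\mbox{for }\ |k|\leq c\,t^{-2/3}\,,
\end{equation}
and
\begin{align}
c\,t^{4/3}&\leq\sum_x(x-vt)^2\,S(x,t)\leq C\,t^{4/3}\,,\label{E:second}\\
c\,t^{2/3}&\leq\sum_x|x-vt|\;S(x,t)\leq C\,t^{2/3}\,,\label{E:first}\\
c\,t^{4/3}&\leq\Big\|\int_0^tP_sw\,ds\Big\|_0^2\leq C\,t^{4/3}\,.\label{E:GK}
\end{align}
The upper bounds also hold when $j''(p)=0$.
\end{theorem}
\begin{proof}
\emph{First step: reduction to the integrated current.} We pass to the moving frame by putting $\rL^k=\rL+ikv$ and $P^k_t=e^{ikvt}P_t$. Identity (\ref{E:dirichlet}) also holds for $\rL^k$. Put
$$
a=\frac{1-e^{-ik}}{ik}\,J-v\,n_0\,,\qquad u_t=\int_0^tP^k_sa\,ds\,,
$$
where the fraction is $1$ for $k=0$. We have $\|a-w\|_k\leq C|k|$. We may therefore replace $w$ by $a$ in Proposition \ref{P:poisson}, and in the estimate of $\ps Lw$ given by Lemma \ref{L:overlap}.

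From $\dot u_t=\rL^ku_t+a$ and (\ref{E:dirichlet}) we obtain the energy identity
\begin{equation}\label{E:energy}
E(t):=\|u_t\|_k^2+2\int_0^t\rD_k(u_s)\,ds=2\re\int_0^t\ps a{u_s}\,ds\,.
\end{equation}
By (\ref{E:continuity}), $P_t^kn_0=n_0-ik\,u_t$ up to a null vector. Since $\Sigma(k,t)=\chi-\re\ps{n_0}{P^k_tn_0}$ and $\|n_0\|_k^2=\chi$, we get
\begin{align*}
2\,\Sigma(k,t)&=\|P^k_tn_0-n_0\|_k^2+\big(\chi-\|P^k_tn_0\|_k^2\big)\\
&=k^2\|u_t\|_k^2+2\int_0^t\rD_k(n_0-ik\,u_s)\,ds\,.
\end{align*}
By (H1) we have $\rD_k(n_0)\leq Ck^2$. Hence
\begin{equation}\label{E:sandwich}
\frac{k^2}2\,\|u_t\|_k^2\leq\Sigma(k,t)\leq k^2\big(E(t)+Ct\big)\,.
\end{equation}
The contraction property also gives $0\leq\Sigma(k,t)\leq2\chi$ for all real $k$.

\smallskip
\emph{Second step: use of the Poisson equation.} Let $\ell\geq\ell_0$ and $|k|\leq1/\ell$. By (\ref{E:dirichlet}) and Proposition \ref{P:poisson},
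\begin{align*}
\frac d{ds}\ps L{u_s}&=\ps La-\ps{\rL^kL}{u_s}-2\rD_k(L,u_s)\\
&=\ps La-\ps a{u_s}-\ps{Z+\varepsilon}{u_s}-2\rD_k(L,u_s)\,.
\end{align*}
The last two terms are bounded by $C\ell^{1/4}\rD_k(u_s)^{1/2}+C\ell^{-1/2}\|u_s\|_k$. Put $\mathsf m=\sup_{s\leq t}E(s)^{1/2}$, which is finite. We integrate, take real parts and use (\ref{E:energy}). For all $s\leq t$ this gives
\begin{equation}\label{E:key}
\Big|\re\ps L{u_s}+\frac12E(s)-s\re\ps La\Big|\leq C\big(\ell^{1/4}t^{1/2}+\ell^{-1/2}t\big)\,\mathsf m\,.
\end{equation}
Both bounds will come from this inequality.

\smallskip
\emph{Third step: the upper bound.} Take $\ell=\lceil\ell_0t^{2/3}\rceil$. We have $|\ps L{u_s}|\leq C\ell\,\mathsf m$ by Lemma \ref{L:local}, and $|\ps La|\leq C\sqrt\ell$ by Lemma \ref{L:overlap}. Taking the supremum over $s$ in (\ref{E:key}), we get $\mathsf m^2\leq Ct^{4/3}+Ct^{2/3}\mathsf m$. Hence
\begin{equation}\label{E:upper}
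\mathsf m\leq C\,t^{2/3}\qquad\mbox{for }\ |k|\leq(2\ell_0)^{-1}t^{-2/3}\,.
\end{equation}
By (\ref{E:sandwich}), $\Sigma(k,t)\leq Ck^2t^{4/3}$ in this range. As $\Sigma\leq2\chi$, this holds for all real $k$ after increasing $C$. We have not yet used $j''(p)\neq0$.

\smallskip
\emph{Fourth step: the lower bound.} Put $c_1=\frac12c_*|j''(p)|$. By Lemma \ref{L:overlap}, there are $\kappa\in(0,1)$ and $\ell_1\geq2\ell_0$ such that
$$
|\re\ps La|\geq c_1\sqrt\ell\qquad\mbox{for }\ \ell\geq\ell_1\,,\ |k|\leq\kappa/\ell\,.
$$
Take now $\ell=\lceil Kt^{2/3}\rceil$ with $K\geq\ell_1$, and $|k|\leq\kappa/\ell$. The quantity $\mathsf m$ does not depend on $\ell$, so (\ref{E:upper}) still applies. Inequality (\ref{E:key}) with $s=t$ gives
$$
|\ps L{u_t}|\geq\big(c_1K^{1/2}-C-CK^{1/4}\big)\,t^{4/3}\,,
$$
where $C$ does not depend on $K$. Fix $K$ so large that the bracket is at least $1$. Since $\|L\|_k\leq C\ell$, we conclude that
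\begin{equation}\label{E:lower}
\|u_t\|_k\geq c\,t^{2/3}\qquad\mbox{for }\ |k|\leq c\,t^{-2/3}\,.
\end{equation}
Together with (\ref{E:sandwich}), this completes the proof of (\ref{E:main}).

\smallskip
\emph{Last step: the moments.} The bounds (\ref{E:GK}) are (\ref{E:upper}) and (\ref{E:lower}) for $k=0$. Dividing (\ref{E:main}) by $k^2$ and letting $k\to0$ gives (\ref{E:second}). Finally
$$
\sum_x|x-vt|\,S(x,t)=\frac1\pi\int_\RR\frac{\Sigma(k,t)}{k^2}\,dk\,.
$$
The integrand lies between $0$ and $\min(Ct^{4/3},2\chi/k^2)$, and it is at least $ct^{4/3}$ for $|k|\leq ct^{-2/3}$. This gives (\ref{E:first}).
\end{proof}

The theorem determines the order of the spreading. It does not identify the limiting profile of $S$, and its upper bounds are not sharp at inflection points of the flux.

\subsection{Examples}
In both examples of Section \ref{SS:examples}, $j''$ is a nonzero constant. Theorem \ref{T:main} thus applies at every density $p\in(0,1)$. In the first example, an arbitrarily small asymmetry of the jumps produces the exponent $2/3$, whatever the strength of the Hamiltonian and whether or not it is integrable.

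For the chains of \cite{A-D}, the Green--Kubo coefficient defined there is, up to normalization,
$$
\liminf_{t\to\infty}\ \frac1t\,\Big\|\int_0^tP_sw\,ds\Big\|_0^2\,.
$$
By (\ref{E:GK}) it is infinite whenever the flux is not identically zero, as conjectured, and the quantity under the limit is of order $t^{1/3}$. By (\ref{E:second}), their normal diffusion strength is also of order $t^{1/3}$.

\section{Application to Classical Lattice Gases}\label{S:classical}
A local rule $b$ with nonnegative rates defines a classical Markov process $(\eta(t))$ on $\{0,1\}^\ZZ$, with generator $B$. This covers all translation invariant exclusion processes with finite range jumps and locally dependent rates. We may assume that the interval $\Lambda$ contains $0$ and $1$. We write $\zeta^{01}$ for $\zeta$ with these two sites exchanged.

\begin{theorem}\label{T:classical}
Assume that the Bernoulli measures are invariant and that $c(\zeta,\zeta^{01})+c(\zeta^{01},\zeta)>0$ whenever $\zeta_0\neq\zeta_1$. Start the process from the Bernoulli measure of density $p\in(0,1)$, and put
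$$
S(x,t)=\Cov\big(\eta_0(0),\eta_x(t)\big)\,,\qquad v=j_B'(p)\,.
$$
If $j_B''(p)\neq0$, then (\ref{E:main}), (\ref{E:second}) and (\ref{E:first}) hold for all $t\geq1$.
\end{theorem}
\begin{proof}
Take $H=0$ and the jump operators $\sqrt{c(\zeta,\zeta')}\,|\zeta'\rangle\langle\zeta|$. They satisfy (H1). The generator $\rL$ commutes with $\Pi$ and acts as $B$ on functions. So (H2) holds, and the flux and the correlation function are the classical ones. The operator $\sigma_0^+\sigma_1^-$ is the sum of the $|\zeta^{01}\rangle\langle\zeta|$ with $\zeta_0=0$ and $\zeta_1=1$. Each of these is a multiple of a jump operator or of the adjoint of one, so (H3) holds. Theorem \ref{T:main} applies.
\end{proof}

As an illustration, let a particle at $x$ jump to an empty site $x+1$ with rate
$$
1+\lambda\,(1-\eta_{x-1}-\eta_{x+2})\,,\qquad|\lambda|<1\,.
$$
This is a lattice gas of Katz--Lebowitz--Spohn type \cite{KLS}. Its divergence is $(\eta_1-\eta_0)\big(1+\lambda(1-\eta_{-1}-\eta_2)\big)$, whose translates telescope, so the Bernoulli measures are invariant. The flux is
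$$
j(\rho)=\rho(1-\rho)\big(1+\lambda(1-2\rho)\big)\,,\qquad j''(\rho)=-2+6\lambda(2\rho-1)\,.
$$
For $\lambda\neq0$ it is cubic, so no exclusion process with constant rates has the same flux. It is matched in our proof by $q=e_0+\lambda\,[e_0,e_1]$. The diffusivity is of order $t^{1/3}$ at every density $p\in(0,1)$ such that $3\lambda(2p-1)\neq1$.

\end{document}
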